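\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{clai}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\Lim}{\operatorname{Lim}}

\title{The closed orbits of smooth steady Euler flows on 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth non-singular steady Euler flow on the $3$-sphere has a closed orbit, and in fact at least two. No assumption is made on the Bernoulli function. More generally, a compact oriented $3$-manifold carries, for some metric, a smooth non-singular steady Euler flow without closed orbits if and only if it is $T^2\times I$ or a torus bundle whose monodromy has trace at least $2$. The proof cuts such a flow along finitely many invariant tori into blocks with cross-sections.
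\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background and the aim of the paper}
A \emph{steady Euler flow} on a compact Riemannian $3$-manifold $M$ is a vector field $X$, tangent to $\partial M$, such that
\[
\nabla_XX=-\nabla p,\qquad \operatorname{div}X=0
\]
for some function $p$. It is \emph{non-singular} if it has no zero, and \emph{aperiodic} if in addition it has no closed orbit. The \emph{Bernoulli function} $B=p+\frac12|X|^2$ is constant along the orbits.

Seifert asked whether every non-singular flow on $S^3$ has a closed orbit. K.~Kuperberg \cite{KK} found a smooth counterexample, and G.~Kuperberg \cite{KG} found a volume-preserving one of class $C^1$. On the other hand, Etnyre and Ghrist \cite{EG1} proved that a \emph{real analytic} non-singular steady Euler flow on $S^3$ has a closed orbit. They treated the solid torus in \cite{EG3}. Their work left the smooth case open.

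\begin{question}\label{q.sphere}
Does every smooth non-singular steady Euler flow on $S^3$ have a closed orbit?
\end{question}

Much is known when $B$ is well behaved. If $B$ is constant, then $X$ is a rescaled Reeb field of a stable Hamiltonian structure. Following Taubes's proof of the Weinstein conjecture \cite{Ta}, Hutchings and Taubes \cite{HT} showed that such a field on a closed oriented $3$-manifold has a closed orbit unless the manifold is a torus bundle; see also Rechtman \cite{Re}. Cardona and Rechtman \cite{CR} studied the aperiodic case in more detail. Cieliebak and Volkov \cite{CV2} reduced the case of a real analytic $B$ to \cite{HT}, and Cardona \cite{Ca} studied Morse--Bott Bernoulli functions.

For a general smooth $B$, Cieliebak and Volkov showed by an example that the reduction to stable Hamiltonian structures fails. In the other direction, Peralta-Salas, Rechtman and Torres de Lizaur \cite{PRT} proved that a counterexample cannot be built with plugs. As far as we know, Question~\ref{q.sphere} has remained open. It is a special case of the following one.

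\begin{question}\label{q.all}
Which compact oriented $3$-manifolds carry a smooth aperiodic steady Euler flow for some metric?
\end{question}

The aim of this paper is to answer both questions. We borrow the strategy used for non-singular Morse--Smale flows by Morgan \cite{Mo}, Wada \cite{Wa} and Chen--Yu \cite{CY}: cut the manifold along level tori of a function attached to the flow, identify each block, and recover the manifold from the way the blocks are glued. In \cite{CY} the function is a Lyapunov function, and the tori are transverse to the flow. Here the tori are invariant, and we need two functions, namely $B$ and the ratio of the vorticity to the velocity. Their critical sets can be wild, so the blocks have no normal form. We show instead that every block of a fine enough decomposition has a cross-section.

\subsection{Some concepts and notation}
All objects are of class $C^\infty$ unless we say otherwise. The manifold $M$ is compact, connected and oriented, and may have boundary. We write $I=[0,1]$.

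\begin{defi}\label{d.euler}
A vector field $X$ tangent to $\partial M$ is an \emph{Euler field} if there are a volume form $\mu$, a $1$-form $\alpha$ and a function $B$ such that
\[
L_X\mu=0,\qquad \alpha(X)>0,\qquad i_Xd\alpha=-dB .
\]
\end{defi}

A non-singular steady Euler flow is an Euler field, with $\alpha=\langle X,\cdot\rangle$. Conversely, let $X$ be an Euler field. Declare $\ker\alpha$ orthogonal to $X$, put $|X|^2=\alpha(X)$, and scale the metric on $\ker\alpha$ so that the volume form is $\mu$. Then $X$ is a steady Euler flow with $p=B-\frac12|X|^2$. This reformulation is standard; see \cite{CV2,PRT}.

Let $X$ be an aperiodic Euler field. An \emph{invariant torus} is a closed connected embedded surface in $M$ to which $X$ is tangent. By Lemma~\ref{l.tori} below, such a surface is indeed a torus, and two of them are equal or disjoint. Let $\T$ be a finite set of invariant tori which includes the components of $\partial M$. Cutting $M$ along $\T$ gives finitely many compact connected manifolds, the \emph{blocks} of $\T$. We identify the interior of a block with a component of $M\smallsetminus\bigcup\T$. A block is \emph{fibered} if it carries a closed $1$-form $\beta$, smooth up to the boundary, with $\beta(X)>0$.

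\subsection{Main results}
The first result describes the aperiodic flows.

\begin{theorem}\label{t.blocks}
Let $X$ be an aperiodic Euler field on $M$. Then there is a finite set of invariant tori, including the components of $\partial M$, all of whose blocks are fibered. On each block, $X$ is up to a time change the suspension of an area-preserving diffeomorphism of the torus or of the closed annulus.
\end{theorem}

The second result answers Question~\ref{q.all}.

\begin{theorem}\label{t.main}
The manifold $M$ carries a smooth aperiodic steady Euler flow for some metric if and only if $M$ is $T^2\times I$, or a torus bundle over the circle whose monodromy has trace at least $2$.
\end{theorem}

In particular, the answer to Question~\ref{q.sphere} is yes. Since Theorem~\ref{t.main} allows boundary, it also gives a second orbit.

\begin{coro}\label{c.two}
Every smooth non-singular steady Euler flow on a rational homology $3$-sphere has at least two closed orbits.
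\end{coro}

The bound is sharp. A Killing field is a steady Euler flow, and the round $S^3$ has non-singular Killing fields with exactly two closed orbits.

\subsection{Further remarks}
A magnetohydrostatic equilibrium is a divergence-free field with $\operatorname{curl}X\times X=\nabla P$. If it is non-singular and tangent to the boundary, it is an Euler field with $B=-P$. So in a smooth bounded domain of $\R^3$ whose closure is not diffeomorphic to $T^2\times I$, for instance in a solid torus, every such equilibrium has a closed field line.

We do not give a new proof of the Weinstein conjecture. Seiberg--Witten theory enters through the broken book decompositions of Colin, Dehornoy and Rechtman \cite{CDR}, which were applied to stable Hamiltonian structures in \cite{CR}. Our argument says nothing about general volume-preserving flows. Also, Etnyre and Ghrist \cite{EG2} found an \emph{unknotted} closed orbit in the analytic case on $S^3$, and we do not know whether this extends to smooth flows.

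\subsection{Outline of the article}
Section~\ref{s.pre} collects elementary facts on aperiodic Euler fields. In Section~\ref{s.reeb} we show that an aperiodic compact invariant set of a Reeb flow is transverse to a closed $1$-form. Theorem~\ref{t.blocks} is proved in Section~\ref{s.blocks}. Theorem~\ref{t.main} and Corollary~\ref{c.two} are proved in Section~\ref{s.main}.

\section{Preliminaries}\label{s.pre}

\subsection{The vorticity field}\label{ss.vort}
Let $X$ be an Euler field, with flow $\phi_s$. Define its \emph{vorticity} $Y$ by $i_Y\mu=d\alpha$. Then $\mu(Y,X,\cdot)=-dB$, so $X(B)=Y(B)=0$. Moreover $L_Xd\alpha=0$ and $L_X\mu=0$, so $[X,Y]=0$. Put
\[
C=\{x\in M: d_xB=0\},\qquad h=\frac{\alpha(Y)}{\alpha(X)} .
\]
The set $C$ consists of the points where $Y$ is a multiple of $X$, and $Y=hX$ on $C$. Since $\phi_s$ preserves $X$ and $Y$, the set $C$ is invariant, and \emph{$h$ is constant on each orbit in $C$}. The function $h$ is smooth on $M$, but it need not be invariant outside $C$.

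Let $\widehat M$ be $M$ if $M$ is closed, and the double of $M$ otherwise. As $X$ is tangent to $\partial M$, reflection extends it to a continuous non-singular field on $\widehat M$. Hence it also has a smooth non-singular extension. We fix one, and we extend $B$ and $h$ smoothly to $\widehat M$. No equation is required outside $M$. The subset $M$ is invariant under the extended flow.

In the rest of this section, $X$ is aperiodic.

\subsection{Invariant tori}
We use the theorem of Schwartz \cite{Sc}: a minimal set of a $C^2$ flow on a closed connected surface is a fixed point, a closed orbit, or the whole surface, and in the last case the surface is a torus.

\begin{lemm}\label{l.schwartz}
Let $S\subset\widehat M$ be a closed embedded surface, and let $Q\subset S\cap M$ be a nonempty compact $X$-invariant set. Then $Q$ contains a component of $S$. This component is a torus on which the flow of $X$ is minimal.
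\end{lemm}

\begin{proof}
Let $X'$ be the orthogonal projection of $X|_S$ to $TS$, for any metric. The orbits in $Q$ stay in $S$, so $X'=X$ on $Q$. Hence $Q$ is invariant under $X'$, with the same orbits. It contains a minimal set, which is neither a fixed point nor a closed orbit. Now apply Schwartz's theorem.
\end{proof}

\begin{lemm}\label{l.tori}
Let $T\subset M$ be a closed connected embedded surface tangent to $X$. Then $T$ is a torus on which the flow is minimal, $B$ is constant on $T$, and $Y$ is tangent to $T$. Two such surfaces are equal or disjoint.
\end{lemm}

\begin{proof}
Apply Lemma~\ref{l.schwartz} with $Q=S=T$. By minimality, two such tori are equal or disjoint, $B$ is constant on $T$, and either $T\subset C$ or $T\cap C=\varnothing$. In the first case $Y=hX$ on $T$. In the second case the tangent planes of $T$ are the planes $\ker dB$, which contain $Y$.
\end{proof}

In particular $Y$ is tangent to $\partial M$, and it has a flow $\psi_t$ on $M$. We have
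\begin{equation}\label{e.psi}
\psi_t(q)=\phi_{th(q)}(q)\qquad\text{for } q\in C .
\end{equation}

\subsection{Two-dimensional orbits}
The flows $\phi_s$ and $\psi_t$ define an action of $\R^2$ which is locally free on $M\smallsetminus C$, as in Arnold's structure theorem \cite{Ar}. We call its orbits in $M\smallsetminus C$ \emph{leaves}.

For each $b$, the set $(M\cap B^{-1}(b))\smallsetminus C$ is a smooth surface without boundary, because $B$ is constant on each component of $\partial M$. The leaves in this surface are open in it, so they are its components. Thus a leaf $O$ is open in $M\cap B^{-1}(b)$ and closed in $M\smallsetminus C$. It is diffeomorphic, through the action, to a quotient $\R^2/\Gamma$ by a discrete subgroup. Put $\Lim O=\overline O\smallsetminus O$.

\begin{lemm}\label{l.leaf}
Let $O$ be a non-compact leaf. Then $\Lim O$ is a nonempty compact subset of $C$, and it contains the $\omega$-limit set, under $X$, of every point of $O$. Moreover, either $\Lim O$ is connected or $h$ is constant on $\Lim O$.
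\end{lemm}

\begin{proof}
The map $\R^2/\Gamma\to M\smallsetminus C$ is proper, so $\Lim O=\overline O\cap C\neq\varnothing$. The group $\Gamma$ is trivial, or it is generated by one element $(s_0,t_0)$. In the second case $t_0\ne0$, since $X$ is aperiodic. In both cases the orbits of $X$ are proper lines in $\R^2/\Gamma$, so their limit points lie in $\Lim O$.

If $\Gamma$ is trivial, then $\Lim O$ is the decreasing intersection of the closures of the images of the connected sets $\{v\in\R^2:|v|\ge r\}$. So it is connected.

Otherwise $\phi_{s_0}\psi_{t_0}$ fixes every point of $O$, hence every $q\in\Lim O$. By \eqref{e.psi}, $\phi_{s_0+t_0h(q)}(q)=q$. Since $X$ is aperiodic, $h(q)=-s_0/t_0$.
\end{proof}

\subsection{Fibered blocks}

\begin{lemm}\label{l.fibered}
Let $N$ be a fibered block. Up to a time change, $X|_N$ is the suspension of an area-preserving diffeomorphism $g$ of a surface $\Sigma$, and one of the following holds.
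\begin{enumerate}
\item $\Sigma=T^2$, $N=M$, and the action of $g$ on $H_1(T^2)$ has trace $2$.
\item $\Sigma$ is an annulus, $g$ is isotopic to the identity, and $N\cong T^2\times I$. The flows on the two boundary tori have the same oriented asymptotic direction in $H_1(N;\R)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Following Tischler \cite{Ti}, perturb $\beta$ to a closed form with rational periods, and rescale it to represent a primitive integral class. This gives a map $\pi\colon N\to S^1$ with $d\pi(X)>0$. As $X$ is tangent to $\partial N$, the map $\pi$ is a fibration. Its fiber $\Sigma$ is a compact connected surface, and the first return map $g$ preserves the area form $i_X\mu|_\Sigma$.

The map $g$ has no periodic point. By Fuller's theorem \cite{Fu}, a homeomorphism of a compact polyhedron with nonzero Euler characteristic has a periodic point. So $\Sigma$ is a torus or an annulus. The Lefschetz number of $g$ is zero. For the torus, this number is $2-\operatorname{tr}g_*$, which gives (1).

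For the annulus, it follows that $g$ acts trivially on $H_1(\Sigma)$. Since $g$ preserves orientation, it preserves each boundary circle and is isotopic to the identity. Fix a lift of $g$ to the universal cover, and let $\rho_0,\rho_1$ be its rotation numbers on the two boundary lines. The lift determines a basis $a,a'$ of $H_1(N)$, where $a$ is the core of $\Sigma$, such that the two asymptotic directions are the rays through $a'+\rho_0a$ and $a'+\rho_1a$. If $\rho_0\neq\rho_1$, the Poincar\'e--Birkhoff theorem (see \cite{Fr}) gives a periodic point of $g$. Hence $\rho_0=\rho_1$.
\end{proof}

\section{Aperiodic invariant sets of Reeb flows}\label{s.reeb}

A contact form is \emph{nondegenerate} if $1$ is not an eigenvalue of the linearized return map of any closed Reeb orbit, including multiple covers. We use the following published results. Here $P$ is a closed oriented $3$-manifold.

\begin{enumerate}
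\item[(R1)] For a contact form $\lambda$ on $P$, the functions $f$ such that $e^f\lambda$ is nondegenerate are dense in $C^\infty(P)$; see \cite[Section 6]{HWZ}.
\item[(R2)] The Reeb field $R$ of a nondegenerate contact form on $P$ is carried by a broken book decomposition \cite[Theorem 1.1]{CDR}. In particular, there are a link $L$ made of closed orbits and a foliation of $P\smallsetminus L$ whose leaves are transverse to $R$ and properly embedded in $P\smallsetminus L$.
\item[(R3)] A cooriented plane field on $P$ which is a positive contact structure near a closed set $A$ is homotopic, relative to $A$, to a positive contact structure \cite{El}, \cite[Theorem 1.1]{BEM}.
\end{enumerate}

\begin{prop}\label{p.reeb}
Let $\lambda$ be any contact form on $P$, with Reeb field $R$. Let $Z\subset P$ be a compact invariant set which contains no closed orbit. Then there is a closed $1$-form $\beta$ on a neighborhood of $Z$ with $\beta(R)>0$ on $Z$.
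\end{prop}

\begin{proof}
We first make $\lambda$ nondegenerate without changing $R$ on $Z$. Let
\[
\mathcal E=\{f\in C^\infty(P): f \text{ and } df \text{ vanish at every point of } Z\}.
\]
This is a closed subspace of $C^\infty(P)$, hence a Baire space. For $f\in\mathcal E$, the Reeb field $R_f$ of $e^f\lambda$ equals $R$ on $Z$. So $Z$ is invariant under $R_f$, and no closed orbit of $R_f$ meets $Z$.

Let $\mathcal E_\ell$ be the set of $f\in\mathcal E$ such that all closed orbits of $R_f$ of period at most $\ell$ are nondegenerate. It is open in $\mathcal E$. To see that it is dense, take $f\in\mathcal E$. The closed orbits of $R_f$ of period at most $\ell$ fill a compact set $Q$ disjoint from $Z$. Choose a function $\chi$ equal to $1$ on an open neighborhood $V_0$ of $Q$, and to $0$ near $Z$. By (R1) there are arbitrarily small $f'$ such that $e^{f+f'}\lambda$ is nondegenerate. We have $f+\chi f'\in\mathcal E$. If $f'$ is small enough, then by compactness every closed orbit of $R_{f+\chi f'}$ of period at most $\ell$ lies in $V_0$. There the contact form is $e^{f+f'}\lambda$, so the orbit is nondegenerate. Thus $\mathcal E_\ell$ is dense.

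By Baire's theorem we can choose $f$ in all $\mathcal E_\ell$, $\ell\in\mathbb N$. Replacing $\lambda$ by $e^f\lambda$, we may assume that $\lambda$ is nondegenerate.

Let $L$ be given by (R2). It is disjoint from $Z$. Choose compact neighborhoods $V\subset\operatorname{Int}V'$ of $Z$ in $P\smallsetminus L$. Fix $z\in Z$, and let $S$ be the leaf of the foliation through $z$. Since $S\cap V'$ is compact, for small $\varepsilon$ the Reeb flow embeds $(S\cap\operatorname{Int}V')\times(-\varepsilon,\varepsilon)$ in $P$. We also require that orbit segments of duration $\varepsilon$ which meet $V$ lie in $\operatorname{Int}V'$.

Let $t$ be the second coordinate of this flow box. Let $\rho\geq0$ be a smooth function with compact support in $(-\varepsilon,\varepsilon)$ and $\rho(0)>0$. By the last requirement on $\varepsilon$, the form $\rho(t)\,dt$ extends by zero to a smooth closed form $\beta_z$ on $\operatorname{Int}V$. We have $\beta_z(R)\ge0$, with strict inequality near $z$. As $Z$ is compact, a finite sum of the forms $\beta_z$ is positive on $R$ along $Z$.
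\end{proof}

\section{Proof of Theorem \ref{t.blocks}}\label{s.blocks}

Let $X$ be an aperiodic Euler field. By Lemma~\ref{l.fibered}, it is enough to find a finite set of invariant tori whose blocks are all fibered. We first describe the plan.

\medskip
\noindent\textbf{Proof ideas.}
\begin{enumerate}
\item We cut along more and more invariant level tori of $B$ and $h$. If this never succeeds, a nested sequence of non-fibered blocks shrinks to a compact set $Z$.
\item On $Z$ the function $B$ is constant, and on $Z\cap C$ we have $Y=cX$ for a single constant $c$.
\item If $c\neq0$, an average of $\alpha$ is a contact form near $Z$, and Proposition~\ref{p.reeb} applies.
\item If $c=0$, then $d\alpha$ is small in $L^4$ on the blocks, and Hodge theory corrects $\alpha$ to a closed form.
\end{enumerate}

\subsection{A nested sequence of blocks}
Let $f$ be $B$ or $h$, regarded as a function on $\widehat M$. Let $J$ be an open interval with rational endpoints which consists of regular values of $f$. Each component of $f^{-1}(J)$ is a product $S\times J$, where $S$ is a closed connected surface and $f$ is the projection to $J$. We call such a component a \emph{slab}. There are countably many slabs.

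From each slab in which some level $S\times\{a\}$ is an invariant torus, choose one such level. This gives a countable, possibly finite or empty, list $T_1,T_2,\dots$ of invariant tori. Let $\T_n$ consist of the components of $\partial M$ and of the $T_i$ with $i\le n$.

Assume, for a contradiction, that every $\T_n$ has a non-fibered block. A block of $\T_{n+1}$ which lies in a fibered block of $\T_n$ is fibered. By K\"onig's lemma there are therefore non-fibered blocks $N_n$ of $\T_n$ whose interiors satisfy $U_1\supset U_2\supset\cdots$. Put
\[
Z=\bigcap_n\overline{U_n},\qquad K=Z\cap C .
\]
The set $Z$ is nonempty, compact and connected. By Lemma~\ref{l.tori} it is invariant under both $X$ and $Y$. Every neighborhood of $Z$ contains $\overline{U_n}$ for large $n$. Hence
\begin{equation}\label{e.bad}
\text{no closed $1$-form defined near $Z$ is positive on $X$ along $Z$.}
\end{equation}

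\begin{clai}\label{c.null}
The function $B$ is constant on $Z$, and $h(K)$ has measure zero.
\end{clai}

\begin{proof}
We first show that $Z$ contains at most three invariant levels of any slab $S\times J$. Suppose that it contains invariant levels $S\times\{a_i\}$ with $a_1<a_2<a_3<a_4$. Consider thin slabs around the levels $a_1$ and $a_3$. They provide tori $S\times\{a\}$ and $S\times\{a'\}$ of our list with $a<a_2<a'<a_4$. For large $n$, both belong to $\T_n$. The open set $S\times(a,a')$ meets $Z$, so it meets $U_n$. Its frontier is disjoint from the connected set $U_n$, so it contains $U_n$. Hence $Z\subset S\times[a,a']$, which is impossible since $a_4>a'$.

Now let $a\in B(Z)$ be a regular value of $B$. The set $Z\cap B^{-1}(a)$ is compact and $X$-invariant. By Lemma~\ref{l.schwartz}, it contains a component of $B^{-1}(a)$, and this is an invariant level of a slab. So $B(Z)$ contains only countably many regular values. By Sard's theorem it has measure zero. Being connected, it is a point.

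Since $h$ is constant on the orbits in $C$, the set $K\cap h^{-1}(a)$ is also compact and $X$-invariant. The same argument shows that $h(K)$ has measure zero.
\end{proof}

\begin{clai}\label{c.noncompact}
Every leaf in $Z$ is non-compact. Consequently $K\neq\varnothing$, and $K$ contains the $\omega$-limit set, under $X$, of every point of $Z$.
\end{clai}

\begin{proof}
By Claim~\ref{c.null}, a leaf $O\subset Z$ is open in $Z$. If it is compact, then $Z=O$. Since $d\alpha(X,Y)=0$, the restriction of $\alpha$ to $O$ is closed. Its pull-back to a tubular neighborhood of $O$ in $\widehat M$ contradicts \eqref{e.bad}. The second assertion follows from Lemma~\ref{l.leaf}.
\end{proof}

\begin{clai}\label{c.const}
The function $h$ is constant on $K$.
\end{clai}

\begin{proof}
For every leaf $O\subset Z$, the function $h$ is constant on $\Lim O\subset K$. Indeed, by Lemma~\ref{l.leaf} we may assume that $\Lim O$ is connected, and then $h(\Lim O)$ is a connected set of measure zero.

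Suppose that $h$ is not constant on $K$. By Claim~\ref{c.null} there is $a\notin h(K)$ such that the compact sets $K_1=K\cap\{h<a\}$ and $K_2=K\cap\{h>a\}$ are both nonempty. Each set $\Lim O$, for $O\subset Z$, lies in one of them.

Choose disjoint open neighborhoods $V_1,V_2$ of $K_1,K_2$. The set $Z\smallsetminus(V_1\cup V_2)$ is compact and is covered by leaves, which are disjoint and open in $Z$. So it meets only finitely many leaves $O_1,\dots,O_r$. The set $Z'=Z\smallsetminus\bigcup_jO_j$ is compact and lies in $V_1\cup V_2$. Put
\[
Z_i=(Z'\cap V_i)\ \cup\bigcup_{\Lim O_j\subset K_i}\overline{O_j},\qquad i=1,2 .
\]
These two sets are nonempty, compact and disjoint, and their union is $Z$. This contradicts the connectedness of $Z$.
\end{proof}

Let $c$ be the value of $h$ on $K$, so that $Y=cX$ on $K$. We show that both $c\neq0$ and $c=0$ are impossible.

\subsection{The case $c\neq0$}
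We use the following averaging argument, which goes back to Schwartzman \cite{Sm}.

\begin{clai}\label{c.average}
Let $u$ be a continuous function on $Z$ which is positive on $K$. Then there is $\tau>0$ such that $\frac1\tau\int_0^\tau u\circ\phi_s\,ds>0$ on $Z$.
\end{clai}

\begin{proof}
Otherwise there are orbit segments in $Z$, with durations tending to infinity, on which the mean of $u$ is at most $0$. A weak limit of their normalized time measures is an invariant probability measure $\nu$ on $Z$ with $\int u\,d\nu\le0$. By Poincar\'e recurrence and Claim~\ref{c.noncompact}, $\nu(K)=1$. This is a contradiction.
\end{proof}

Assume that $c\neq0$. The function $c\,\alpha(Y)$ equals $c^2\alpha(X)>0$ on $K$. Let $\tau$ be given by Claim~\ref{c.average} for this function, and put
\[
\alpha'=\frac1\tau\int_0^\tau\phi_s^*\alpha\,ds .
\]
The flow $\phi_s$ preserves $X$, $Y$ and $d\alpha$. Hence $\alpha'(X)>0$ and $d\alpha'=d\alpha$ on $M$, and $c\,\alpha'(Y)>0$ on $Z$. Therefore
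\[
\alpha'\wedge d\alpha'=\alpha'(Y)\,\mu
\]
has the sign of $c$ along $Z$.

Extend $\alpha'$ to $\widehat M$, keeping $\alpha'(X)>0$. Orient $\widehat M$ so that $\alpha'$ is a positive contact form near $Z$. Apply (R3) to $\ker\alpha'$ and a small closed neighborhood of $Z$. We get a contact form $\lambda$ on $\widehat M$ which equals $\alpha'$ near $Z$. On $Z$ its Reeb field is $R=Y/\alpha'(Y)$. In particular $Z$ is invariant under $R$.

The field $R$ has no closed orbit in $Z$. Indeed, suppose that $\psi_t(z)=z$ with $z\in Z$ and $t\neq0$. Since the two flows commute, $\psi_t$ fixes the closure of the $X$-orbit of $z$ pointwise. By Claim~\ref{c.noncompact}, this closure contains a point $q\in K$. Then \eqref{e.psi} gives $\phi_{ct}(q)=q$, which is impossible because $ct\neq0$.

By Proposition~\ref{p.reeb}, there is a closed $1$-form $\beta$ near $Z$ with $\beta(R)>0$ on $Z$. On $K$ we have $R=X/\alpha'(X)$, so $\beta(X)>0$ on $K$. Let $\tau'$ be given by Claim~\ref{c.average} for the function $\beta(X)$. The form
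\[
\frac1{\tau'}\int_0^{\tau'}\phi_s^*\beta\,ds
\]
is defined and closed on a smaller neighborhood of $Z$, and it is positive on $X$ along $Z$. This contradicts \eqref{e.bad}.

\subsection{The case $c=0$}
The idea of cutting off $d\alpha$ and subtracting a small primitive is modeled on the structure theory of stable Hamiltonian structures in \cite{CV1}. In our situation $d\alpha$ need not be uniformly small near $Z$, so we work in $L^4$.

Fix a metric on $\widehat M$. Let $\sigma_n$ be the $2$-form on $\widehat M$ which equals $d\alpha$ on $U_n$ and $0$ elsewhere. It is closed in the sense of distributions. Indeed, $Y$ is tangent to $\partial N_n$, so $d\alpha=i_Y\mu$ restricts to zero there, and for every smooth function $f$,
\[
\int_{\widehat M}df\wedge\sigma_n=\int_{\partial N_n}f\,d\alpha=0 .
\]
As $c=0$, the form $d\alpha$ vanishes on $K$. By Claim~\ref{c.null}, the set $Z\smallsetminus K$ lies in a smooth surface, so it has volume zero. Therefore
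\[
\|\sigma_n\|_{L^4}^4\le\int_{\overline{U_n}}|d\alpha|^4\longrightarrow\int_Z|d\alpha|^4=0 .
\]

Let $G$ be the Green operator of the Hodge Laplacian of $\widehat M$. Then
\[
\sigma_n=H_n+d\eta_n,\qquad \eta_n=d^*G\sigma_n,
\]
where $H_n$ is harmonic and $H_n\to0$. The elliptic estimate in $L^4$ gives $\eta_n\to0$ in $W^{1,4}$. Since the dimension is $3$, it follows that $\eta_n\to0$ uniformly. By elliptic regularity, $\eta_n$ is smooth on $U_n$.

Next we remove the harmonic term. Let $\mathcal H_n$ be the space of harmonic $2$-forms on $\widehat M$ whose restriction to $U_n$ is exact. On $U_n$ we have $H_n=d(\alpha-\eta_n)$, so $H_n\in\mathcal H_n$. The spaces $\mathcal H_n$ increase and have bounded dimension. So there is $m$ with $\mathcal H_n=\mathcal H_m$ for all $n\ge m$.

The inclusion $U_m\subset N_m$ is a homotopy equivalence. Hence each element of a basis of $\mathcal H_m$ has a primitive which is smooth on the compact manifold $N_m$. Taking linear combinations, we obtain for $n\geq m$ forms $\theta_n$ on $U_m$ with $d\theta_n=H_n$ and $\sup|\theta_n|\to0$.

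For $n\ge m$, the form
\[
\beta_n=\alpha-\eta_n-\theta_n
\]
is smooth, closed and bounded on $U_n$. For large $n$ it satisfies $\beta_n(X)\ge\frac12\min_M\alpha(X)>0$. Fix such an $n$. Using a collar, choose an embedding $j\colon N_n\to U_n$ which is $C^1$-close to the identity of $N_n$. Then $dj(X)$ is uniformly close to $X\circ j$, so $j^*\beta_n$ is a smooth closed form on $N_n$ which is positive on $X$. Thus $N_n$ is fibered, contrary to its choice.

Both cases are impossible. Hence all blocks of some $\T_n$ are fibered, and Theorem~\ref{t.blocks} is proved. \qed

\section{Proof of Theorem \ref{t.main}}\label{s.main}

\begin{proof}[Proof of Theorem \ref{t.main}]
\emph{Necessity.} Let $X$ be an aperiodic Euler field, and let $\T$ be given by Theorem~\ref{t.blocks}. If $\T$ is empty, then $M$ is a torus bundle with monodromy of trace $2$, by Lemma~\ref{l.fibered}(1).

Otherwise every block has boundary, and is $T^2\times I$ by Lemma~\ref{l.fibered}(2). As $M$ is connected, the blocks are glued in a chain or in a cycle. A chain gives $M\cong T^2\times I$. A cycle gives a torus bundle in which the tori of $\T$ are fibers. Let $A\in SL_2(\Z)$ be its monodromy. By Lemma~\ref{l.fibered}(2), each block carries the oriented asymptotic direction of one boundary torus to that of the other. So $A$ preserves a ray in $H_1(T^2;\R)$. Its eigenvalues are therefore positive, and $\operatorname{tr}A\ge2$.

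\medskip
\emph{Sufficiency.} It is enough to give an aperiodic Euler field on each manifold. The examples are elementary, and we claim no novelty for them. On $T^2\times I$, take the flat metric and a constant field of irrational slope tangent to the tori.

If $\operatorname{tr}A=2$, then $A$ is conjugate to $(x,y)\mapsto(x,y+kx)$ for some $k\in\Z$. For irrational $\theta$, the map $(x,y)\mapsto(x+\theta,y+kx)$ of $T^2$ preserves area and has no periodic point. Its suspension field $\partial_t$ is an Euler field, with $\alpha=dt$ and $B=0$.

If $\operatorname{tr}A>2$, choose real linear coordinates $x,y$ on the universal cover of $T^2$ in which $A=\operatorname{diag}(e^\ell,e^{-\ell})$, with $\ell>0$. Then $M$ is the quotient of $T^2\times\R$ by
\[
(x,y,t)\mapsto(e^\ell x,e^{-\ell}y,t-\ell).
\]
Choose a positive $\ell$-periodic function $u(t)$ such that $u+u'$ takes both signs. Then there is a positive $\ell$-periodic function $v(t)$ with $\int_0^\ell v(u+u')\,dt=0$. The objects
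\[
X=v(t)e^{-t}\partial_x,\qquad \alpha=u(t)e^t\,dx,\qquad \mu=dx\wedge dy\wedge dt
\]
descend to $M$. We have $L_X\mu=0$ and $\alpha(X)=uv>0$. The form $i_Xd\alpha=-v(u+u')\,dt$ is exact on $M$. So $X$ is an Euler field. Its orbits are lines of irrational slope in the fibers, and none is closed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.two}]
We use the notation of Subsection~\ref{ss.vort}, which does not require aperiodicity. If $B$ is constant, then $C=M$, and $h$ is constant along all orbits.

Suppose first that $B$ and $h$ are both constant. Then $d\alpha=h\,i_X\mu$. If $h=0$, then $\alpha$ is closed, hence exact, which contradicts $\alpha(X)>0$. So $\alpha$ is a contact form with Reeb field $X/\alpha(X)$. Every Reeb field on a closed $3$-manifold has at least two closed orbits, by Cristofaro-Gardiner and Hutchings \cite{CH}.

In the remaining cases $X$ has a non-constant first integral $f$, equal to $B$ or $h$. Let $S$ be a component of a regular level of $f$. It is invariant and two-sided, and it separates $M$ because $b_1(M)=0$. Each of the two sides is a compact manifold with boundary $S$, so it is neither $T^2\times I$ nor a torus bundle. By Theorem~\ref{t.main}, each side contains a closed orbit. If $S$ contains no closed orbit, these two orbits are distinct.

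Suppose finally that $S$ contains a closed orbit. The flow on $S$ preserves the area form $\omega$ defined by $df\wedge\omega=\mu$ along $S$. The return map to a small transverse arc in $S$ then fixes a point, and preserves the orientation of the arc and the length element $i_X\omega$. So it is the identity near that point, and $X$ has infinitely many closed orbits.
\end{proof}

\end{document}
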